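\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}

\newcommand{\Q}{\mathbb Q}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\T}{\mathbb T}
\DeclareMathOperator{\Td}{Td}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Aspherical symplectic geography}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

This note proves one result about the Chern numbers of aspherical symplectic
manifolds. Throughout, $\Sigma$ is a closed oriented surface of genus two.

\begin{theorem}\label{main}
Let $M$ be a closed stably almost complex manifold of dimension $2n$ with
$(-1)^nc_n[M]>0$. For every sufficiently large $m$, a positive multiple of
$M\times\Sigma^m$ is complex cobordant to a closed, connected, aspherical
symplectic manifold.
\end{theorem}

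Hyperbolisation \cite{gromov-groups,DJ} puts an aspherical manifold in every
oriented cobordism class, but it does not produce symplectic forms.
Theorem~\ref{main} is a stable symplectic counterpart. Its hypothesis is the
strict form of the inequality $(-1)^n\chi\geq0$ which the Hopf--Thurston
conjecture predicts for aspherical manifolds. The theorem shows that no other
constraint on the ratios of Chern numbers survives multiplication by surfaces.
It says nothing about classes with $(-1)^nc_n\leq0$. The factor $\Sigma^m$
cannot be omitted, since an aspherical symplectic 4-manifold has $c_1^2\geq0$
\cite{taubes,liu}.

Algebraic geometry is quite different. An aspherical projective manifold has no
rational curves, so its canonical bundle is nef \cite{mori} and
$(-1)^nc_1^n\geq0$. Gromov \cite{gromov-kahler} proved that the Todd genus of a
K\"ahler hyperbolic manifold satisfies $(-1)^n\Td>0$, and a conjecture of
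Koll\'ar \cite[18.12.1]{kollar} predicts $(-1)^n\Td\geq0$ for all aspherical
projective manifolds. Taking $M$ to be a ruled surface over $\Sigma$ blown up at
five points shows that all of these inequalities fail for aspherical symplectic
manifolds.

Symplectic Chern numbers were studied, without asphericity, by Halic
\cite{halic} and Pasquotto \cite{pasquotto}. The closest earlier work is that of
Wu \cite{wu}, who found aspherical symplectic manifolds with
$c_1\cdot[\omega]^{n-1}>0$. Wu takes fibre powers of a torus bundle over a
surface, so that the twisting of the fibres outweighs the curvature of the base.
We use the same idea with hyperbolic fibres and higher-dimensional bases. (All
the Chern numbers of Wu's examples vanish.)

The proof of Theorem~\ref{main} relies on three known results, stated below as
Theorems~\ref{thurston}, \ref{morita} and~\ref{gompf}. By a \emph{surface
bundle} we mean an oriented fibre bundle whose fibre is a closed connected
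surface of genus at least two. We write $V$ for its vertical tangent bundle,
viewed as a complex line bundle, and $e=c_1(V)$.

\begin{theorem}[Thurston \cite{thurston}]\label{thurston}
Let $\pi\colon E\to B$ be a surface bundle over a closed manifold. There is a
closed 2-form $\eta$ on $E$ which is positive on the fibres. For any such $\eta$
and any symplectic form $\omega$ on $B$, the form $\pi^*\omega+t\eta$ is
symplectic for all small $t>0$, and $TE\cong\pi^*TB\oplus V$ as complex vector
bundles. The bound on $t$ is uniform when $\omega$ varies in a compact family.
\end{theorem}

A \emph{tower} of height $k$ is a sequence of surface bundles
\[
T=T_k\to T_{k-1}\to\cdots\to T_1\to T_0=\text{point}.
\]
A tower is aspherical and has $(-1)^k\chi>0$. By Theorem~\ref{thurston} it is
symplectic, and its complex tangent bundle is the sum of the $k$ vertical line
bundles. Products of towers are towers. Reversing the orientation of the surface
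$T_1$, while keeping the orientations of the other fibres, gives a second tower
on the same manifold with the opposite orientation. It is this step which takes
us outside K\"ahler geometry.

\begin{theorem}[Morita \cite{morita}, see also Miller \cite{miller}]\label{morita}
For each $k\geq1$ there is a surface bundle $E\to B$ over a tower of height $k$
with $e^{k+1}[E]\neq0$.
\end{theorem}

We recall where these bundles come from. One iterates the construction of Atiyah
and Kodaira \cite{atiyah,kodaira}. Suppose that $E\to B$ is the last stage of a
tower of height $k$, with $e^k[E]\neq0$. The bundle $E\times_BE\to E$ has a
diagonal section, whose class $D$ satisfies $D^2=eD$. Morita finds a finite cover
in which $D$ becomes divisible by two. The double cover branched along the
preimage of the diagonal is a surface bundle over a finite cover of $E$, and its
vertical Euler class is the pull-back of $e-D/2$. Since $e^{k+1}=0$, we have
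$(e-D/2)^{k+1}=(2^{-k-1}-1)e^kD\neq0$.

To keep track of Chern numbers in all dimensions at once, let
$A=\Q[q_2,q_3,\ldots]$ and put
\[
\psi(x)=1-x+q_2x^2+q_3x^3+\cdots .
\]
For a closed stably almost complex $2n$-manifold $M$ with Chern roots $x_i$,
write $\psi(TM)=\prod\psi(x_i)$ and
\[
\Phi(M)=\langle\psi(TM),[M]\rangle\in A.
\]
Then $\Phi$ is additive and multiplicative, its constant term is $(-1)^nc_n[M]$,
and $\Phi(\Sigma)=2$. Up to sign, the coefficient of $q_{i_1}\cdots q_{i_l}$ is
the characteristic number given by the monomial symmetric function of the
partition $(i_1,\ldots,i_l,1,\ldots,1)$ of $n$. So, in a given dimension, $\Phi$
determines all Chern numbers, and hence the complex cobordism class
\cite{stong}.

Let $P\subset A$ be the set of linear combinations, with positive rational
coefficients, of the polynomials $\Phi(T)$ of towers. It contains $1$ and is
closed under sums and products. The algebra in the next proof is of the kind
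familiar from positivity theorems such as Handelman's \cite{handelman}.

\begin{lemma}\label{cone}
Every polynomial in $A$ with positive constant term belongs to $P$.
\end{lemma}

\begin{proof}
Let $I$ be the set of $f\in A$ such that $1+tf\in P$ for every $t\in\Q$. The
identities
\begin{align*}
2\bigl(1+t(f+f')\bigr)&=(1+2tf)+(1+2tf'),\\
2(1+tff')&=(1+tf)(1+f')+(1-tf)(1-f')
\end{align*}
show that $I$ is a vector space which is closed under multiplication. It is
therefore enough to prove that each variable lies in $I$.

Let $k\geq1$ and suppose that $q_2,\ldots,q_k\in I$ (an empty assumption when
$k=1$). Take $\pi\colon E\to B$ as in Theorem~\ref{morita}, with fibres of genus
$g$, and put $\kappa=e^{k+1}[E]$. The fibre product $E_l$ of $l$ copies of $E$
over $B$ is a tower. Its tangent bundle is the sum of $TB$ and the $l$
pull-backs of $V$. Integrating over the fibres gives
\[
\Phi(E_l)=\bigl\langle\psi(TB)\,(\pi_*\psi(e))^l,[B]\bigr\rangle,
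\qquad
\pi_*\psi(e)=(2g-2)+\sum_{j=1}^kq_{j+1}\,\pi_*(e^{j+1}).
\]
Since $\dim B=2k$, the class $\psi(TB)$ involves only $q_2,\ldots,q_k$.
Moreover, $q_{k+1}$ multiplies a class of top degree. It follows that
\[
\frac{\Phi(E_l)}{(2g-2)^l}=|\chi(B)|+h_l+\frac{l\kappa}{2g-2}\,q_{k+1},
\]
where $h_l$ is a polynomial in $q_2,\ldots,q_k$ with no constant term. By
assumption $h_l\in I$, so $1-h_l\in P$. Adding this, we obtain
\[
|\chi(B)|+1+\frac{l\kappa}{2g-2}\,q_{k+1}\in P\qquad\text{for all }l\geq1.
\]
Reversing the orientation of the bottom surface of $B$ gives the same conclusion
with $-\kappa$ in place of $\kappa$. Thus $1+tq_{k+1}\in P$ for arbitrarily large
rational $t$ of both signs. By convexity, $q_{k+1}\in I$.
\end{proof}

Lemma~\ref{cone} already gives a disconnected version of Theorem~\ref{main}. We
still have to join the components without changing the Chern numbers or losing
asphericity. For this we use symplectic sums.

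\begin{theorem}[Gompf \cite{gompf}]\label{gompf}
Let $D$ be a closed symplectic manifold, symplectically embedded in codimension
two, with trivial normal bundle, in each of the closed symplectic manifolds $X$
and $X'$. Remove tubular neighbourhoods of $D$ and glue the boundaries
$D\times S^1$ by a bundle map reversing the circles. The result $X\#_DX'$ has a
symplectic form which agrees with the given ones away from a small neighbourhood
of $D$.
\end{theorem}

The sum replaces two copies of $D\times\text{disc}$ by $D\times\text{annulus}$.
Computing with connections which are products over these regions gives
\begin{equation}\label{sum}
\Phi(X\#_DX')=\Phi(X)+\Phi(X')-\Phi(D\times\CP^1).
\end{equation}
The last term vanishes when $D$ has the two-torus $\T$ as a symplectic factor.

Call a compact connected manifold \emph{good} if it is aspherical and each
boundary component is aspherical and $\pi_1$-injective. A connected manifold
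obtained by gluing good manifolds along boundary components is good, because it
is a graph of aspherical spaces with injective edge groups \cite{scott-wall}. A
bundle over a good manifold with closed aspherical fibre is good, by the
homotopy exact sequence.

\begin{lemma}\label{complement}
Let $F$ be a closed connected oriented surface and let $G$ be a compact
connected oriented surface with at most one boundary circle. Let $a\subset F$
and $b\subset G$ be non-separating simple closed curves, with open annular
neighbourhoods $\nu a$ and $\nu b$. Then
$C=(F\times G)\setminus(\nu a\times\nu b)$ is good.
\end{lemma}

\begin{proof}
Put $F'=F\setminus\nu a$ and $G'=G\setminus\nu b$. We obtain $C$ from
$F\times G'$ by attaching $F'\times b\times[-1,1]$ along its two ends. Both ends
are $\pi_1$-injective in $F\times G'$. So $C$ is aspherical, and $\pi_1C$ is an
HNN extension of $\Gamma=\pi_1F\times\pi_1G'$, with stable letter $s$. The
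boundary component $F\times\partial G$, if present, is $\pi_1$-injective in
$F\times G'$ and hence in $C$.

The remaining boundary component is $a\times b\times\mu$, where $\mu$ is a
meridian of the torus $a\times b$. Following the four sides of a normal square,
we find $\mu=sus^{-1}u^{-1}$, where $u\in\pi_1F$ has intersection number $\pm1$
with $a$. This element $u$ lies in neither edge subgroup. By Britton's lemma, no
non-zero power of $\mu$ lies in $\Gamma$. Since $\pi_1(a\times b)$ injects into
$\Gamma$, the 3-torus is $\pi_1$-injective.
\end{proof}

The next lemma lets us trade the base of a bundle for a torus over which the
bundle is trivial.

\begin{lemma}\label{link}
Let $S$ be a closed connected surface of positive genus with an area form. There
is a closed 4-manifold $Y$ with a smooth family of symplectic forms
$\omega_\epsilon$, $0\leq\epsilon\leq\epsilon_0$, a map $\rho\colon Y\to S$, and
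disjoint surfaces $S',L\subset Y$ with trivial normal bundles, such that:
\begin{enumerate}
\item $\rho\colon S'\to S$ is a symplectomorphism for every $\epsilon$;
\item $L$ is a torus, $\rho(L)$ is a point, and $L$ is symplectic of area
$\epsilon$ when $\epsilon>0$;
\item the complements of tubular neighbourhoods of $L$ and of $L\cup S'$ are
good;
\item the numbers $c_1^2$, $c_2$ and $c_1\cdot\rho^*v$, for $v\in H^2(S)$, are
the same for $Y$ as for $S\times\Sigma$ with its projection to $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use, twice, Gompf's device of making a Lagrangian torus symplectic by a small
perturbation \cite{gompf}. Fix an area form $\sigma$ on $\Sigma$, non-separating
simple closed curves $a\subset S$ and $b\subset\Sigma$, and a point $p\in\Sigma$
outside the closure of $\nu b$. Choose closed 1-forms $\alpha$ on $S$ and $\beta$
on $\Sigma$ which restrict to nowhere vanishing forms of period one on $a$ and
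$b$, with $\beta=0$ near $p$.

Add a small positive multiple of $\alpha\wedge\beta$ to the product form on
$S\times\Sigma$. This makes the torus $L_0=a\times b$ symplectic and leaves the
form on $S'=S\times\{p\}$ unchanged. Give $L_0\times\Sigma$ the product of the
induced form on $L_0$ with $\sigma$, and let
\[
Y=(S\times\Sigma)\,\#_{L_0=L_0\times\{p\}}\,(L_0\times\Sigma),
\]
with symplectic form $\omega_0$.

Pick $x\in a$ and consider the Lagrangian torus $L=\{x\}\times b\times b$ in the
second summand $a\times b\times\Sigma$. Let $\beta_1,\beta_2$ be the pull-backs of
$\beta$ from the last two factors of this summand. The closed form
$\beta_1\wedge\beta_2$ vanishes near the gluing region, so it extends by zero to
$Y$. Put $\omega_\epsilon=\omega_0+\epsilon\,\beta_1\wedge\beta_2$.

To define $\rho$, deform the projection $S\times\Sigma\to S$ inside
$\nu a\times\nu b$, keeping its values there in $\nu a$, so that near $L_0$ it is
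the normal projection to $L_0$ followed by $L_0\to a$. Extend it over the second
summand as the projection to $a$. Properties 1 and 2 are now clear.

Cut either complement in property 3 along the gluing 3-torus. Both pieces have
the form described in Lemma~\ref{complement}, with $F=S$ and $F=L_0$
respectively. This proves property 3.

Finally, $Y$ has the Euler characteristic and signature of $S\times\Sigma$, and
so the same $c_2$ and $c_1^2$. For $y\in S$ outside the closure of $\nu a$, the
regular fibre $\rho^{-1}(y)=\{y\}\times\Sigma$ has a neighbourhood which is
untouched by the sum. This proves property 4.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The constant term of $\Phi(M)$ is positive, so $\Phi(M)\in P$ by
Lemma~\ref{cone}. Multiplying a tower by $\Sigma$ raises its height by one and
doubles $\Phi$. Hence, for every large $k$, clearing denominators gives a finite
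list $\mathcal T$ of towers of height $k$, with repetitions allowed, and an
integer $r>0$ such that
\begin{equation}\label{list}
\sum_{T\in\mathcal T}\Phi(T\times\Sigma)=r\,\Phi(M\times\Sigma^m),
\qquad m=k+1-n.
\end{equation}
We will join the terms on the left by chains of manifolds with $\Phi=0$. Each
chain removes the stages of one tower in turn, until only a torus is left.

Fix $T\in\mathcal T$. For $1\leq i\leq k$, choose a closed 2-form $\eta_i$ on
$T_i$ which is positive on the fibres of $T_i\to T_{i-1}$. We use the same
symbol for its pull-backs. Starting from $F_0=T$, define towers $F_j$ of height
$k-j$ as follows. Given $F_j$ with $j<k$, let $S_j$ be its bottom surface. This
is a fibre of $T_{j+1}\to T_j$, so $\eta_{j+1}$ is an area form on it.
Lemma~\ref{link} gives $\rho_j\colon Y_j\to S_j$ and surfaces
$S_j',L_j'\subset Y_j$, where $L_j'$ denotes the torus. Let $F_{j+1}$ be the
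fibre of $F_j\to S_j$ over the point $\rho_j(L_j')$. The last of these, $F_k$, is
a point.

For $0\leq j<k$, let $W_j\to Y_j$ be the pull-back of $F_j\to S_j$ by $\rho_j$.
It is an iterated surface bundle over $Y_j$, and it carries the closed form
\[
t_{j+1}\,\omega_\epsilon+\sum_{i=j+2}^kt_i\eta_i .
\]
On $F_j$ we use the form $\sum_{i=j+1}^kt_i\eta_i$. Put $t_1=1$ and choose
$t_2,\ldots,t_k>0$ in turn, each sufficiently small. By Theorem~\ref{thurston},
applied one stage at a time, we can arrange that these forms are symplectic for
every $j$ and every $\epsilon$ in the range given by Lemma~\ref{link}.

Having done this for all $T\in\mathcal T$, choose a single small $\delta>0$ and
take $\epsilon=\delta/t_{j+1}$ on each $W_j$. Give $\T$ area $\delta$ and set
\[
X_j=W_j\times\T^j .
\]
This is a symplectic manifold of dimension $2k+2$. The preimages in $X_j$ of
$S_j'$ and $L_j'$ are disjoint symplectic submanifolds of codimension two with
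trivial normal bundles. By properties 1 and 2 of Lemma~\ref{link}, they are
symplectomorphic to
\[
D_j=F_j\times\T^j\qquad\text{and}\qquad D_{j+1}=F_{j+1}\times\T^{j+1}
\]
respectively. So Theorem~\ref{gompf} gives a symplectic manifold
\[
X_T=X_0\,\#_{D_1}\,X_1\,\#_{D_2}\cdots\#_{D_{k-1}}\,X_{k-1}.
\]
It still contains $D_k=\T^k$, whose symplectic form does not depend on $T$. Sum
the manifolds $X_T$ along $D_k$ with distinct fibres of
$\T^k\times\Sigma\to\Sigma$. The result is a closed connected symplectic
manifold $X$.

Cut $X$ along all the hypersurfaces $D_j\times S^1$ used in these sums. One piece
is the product of $\T^k$ with the complement of some discs in $\Sigma$. Every
other piece is a bundle, with fibre $F_{j+1}\times\T^j$, over one of the
complements in property 3 of Lemma~\ref{link}. All the pieces are good, and so
$X$ is aspherical.

It remains to compute $\Phi(X)$. For $j\geq1$, both $X_j$ and $D_j$ have a factor
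$\T$, as does $\T^k\times\Sigma$. By \eqref{sum}, $\Phi(X)$ is therefore the sum
over $T\in\mathcal T$ of the terms $\Phi(W_0)$. Let $\mathcal V$ be the vertical
tangent bundle of $T\to S_0$, and let $v\in H^*(S_0;A)$ be the integral of
$\psi(\mathcal V)$ over the fibres. Then
\[
\Phi(W_0)=\langle\psi(TY_0)\,\rho_0^*v,[Y_0]\rangle .
\]
The same formula, with $S_0\times\Sigma$ in place of $Y_0$, computes
$\Phi(T\times\Sigma)$. The two are equal by property 4 of Lemma~\ref{link}. Now
\eqref{list} gives $\Phi(X)=r\,\Phi(M\times\Sigma^m)$. Since the dimensions
agree, $X$ is complex cobordant to $r$ copies of $M\times\Sigma^m$.
\end{proof}

Finally, for the Todd genus no sums are needed and the dimension can be made
explicit. If $E\to B$ is a bundle of genus $g$ surfaces over a surface, fibre
integration as in Lemma~\ref{cone} gives
\[
\Td(E_l)=\tfrac14(1-g)^{l-1}\bigl(\chi(E)+l\,\operatorname{sign}(E)\bigr).
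\]
Catanese and Rollenske \cite{CR} constructed Kodaira fibrations with
$c_1^2/c_2=8/3$, that is, with $\operatorname{sign}(E)=2\chi(E)/9$. After we
reverse the orientation of the base, $E_{n-1}$ has $(-1)^n\Td<0$ for every
$n\geq6$. Towers are symplectically hyperbolic, meaning that the symplectic form
has a bounded primitive on the universal cover \cite[Corollary~2.2]{kedra}. So
Gromov's inequality for K\"ahler hyperbolic manifolds fails for symplectically
hyperbolic manifolds in every even dimension from twelve onwards.

\end{document}
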